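\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Wave chaos for an explicit scatterer]{Wave Chaos for an Explicit Singular Scatterer on the Square Torus}
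\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit a deterministic Schr\"odinger operator on the square torus for which the three standard predictions of quantum chaos can be proved. The potential is given by an explicit formula. It is integrable, it is smooth away from a single point, and it can be confined to an arbitrarily small disc. In each parity class the level spacings of the {\em whole} spectrum follow the law of the Gaussian Orthogonal Ensemble. Moreover, a full density subsequence of the eigenfunctions equidistributes in phase space and converges locally to Berry's random wave. The operator is fixed, and we do not average over any parameter.
\end{abstract}

\maketitle

\section{Introduction}

A quantum system with chaotic classical dynamics is expected to have three features. Its level spacings should be those of large random matrices \cite{BGS}, its eigenfunctions should equidistribute in phase space, and at the scale of the wavelength they should look like Gaussian random waves \cite{Berry}. \v{S}eba \cite{Seba} proposed that one singular point, placed in an integrable billiard, is enough to produce such ``wave chaos''. He argued that a delta potential in a rectangle has the spacings of the Gaussian Orthogonal Ensemble (GOE) and Gaussian eigenfunctions.

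For the delta potential most of this picture has not survived. At fixed coupling the new eigenvalues cling to the old ones \cite{RU}. At strong coupling one expects intermediate statistics rather than those of the GOE \cite{BoGeSc}. The Gaussian law fails for diophantine rectangles \cite{KU2}. On the cubic three-torus Lutsko \cite{Lutsko} has recently determined the spacing law, and it is not that of the GOE either. On the positive side, Kurlberg and Uebersch\"ar \cite{KU} proved that almost all new eigenfunctions on the square torus equidistribute in phase space. These eigenfunctions, however, have density zero in the spectrum, since a perturbation of rank one moves only one state in each Laplace eigenspace.

In this paper we carry out \v{S}eba's proposal with a different singularity. We write down a potential on the square torus which is singular at one point and mixes each typical eigenspace completely, and we prove all three predictions for the whole spectrum. GOE statistics have been proved for certain {\em random} Schr\"odinger operators \cite{VV}, and equidistribution without classical ergodicity is known for random eigenbases \cite{Zelditch} and for random nonlocal perturbations of the Laplacian \cite{CG}. We know of no earlier explicit Schr\"odinger operator on a compact surface whose spectrum has been shown to have GOE statistics.

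\subsection{Spectrum of the scatterer}
Let $\T^2=\R^2/2\pi\Z^2$, with Lebesgue measure normalized to have mass one. Put
$$
Q(k)=k_1^2+\vartheta k_1k_2+\vartheta^2k_2^2,\quad \vartheta=2^{1/3},\qquad A(t)=\exp(-t^{4/5}).
$$
The form $Q$ is positive definite. For $l\geq1$ let $p_l$ be the least prime exceeding $2^{8^l}$. Cut $I_l=[16^l,16^{l+1})$ into $p_l-1$ half-open intervals of equal length, which we call {\em steps}. Let $\chi_l$ be equal to the Legendre symbol $(\frac{m}{p_l})$ on the $m$-th step, and to zero outside $I_l$. Let $\varrho$ be the probability density proportional to $\exp(-1/(1-t^2))$ on $(-1,1)$, and set
$$
\chi=\sum_{l\geq 1}\chi_l,\qquad f=\sum_{l\geq1}\chi_l*\varrho_l,\qquad \varrho_l(t)=p_l^2\varrho(p_l^2t).
$$
The scatterer is
\begin{equation}\label{V}
V(x)=\sum_{k\in\Z^2\setminus\{0\}}A(\log Q(k))\,f(\log Q(k))\,e^{i\langle k,x\rangle}.
\end{equation}
By Lemma~\ref{lem:V}, $V$ is a real, even, integrable function which is smooth away from the origin. We study
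$$
H=-\Delta+\cV,\qquad \cV=\alpha V+V_0,
$$
where $\alpha\neq0$ is real and $V_0$ is any smooth, real, even function of mean zero. One may take $V_0=0$. One may also choose $V_0$ so that $\cV$ is constant outside a given disc about the origin. As for the point scatterer, the classical limit at high energy is the integrable geodesic flow, apart from the null set of trajectories which hit the origin.

The operator $H$ is defined by its quadratic form and has discrete spectrum (Section~\ref{sec:reduction}). It commutes with $x\mapsto -x$, and as usual we remove this symmetry. Throughout we fix a parity, even or odd. We denote by $E_1\leq E_2\leq\cdots$ the eigenvalues of that parity, and by $\psi_1,\psi_2,\dots$ any corresponding orthonormal basis of real eigenfunctions.

\subsection{Local statistics}
Let $\Lambda_n=\{\xi\in\Z^2:|\xi|^2=n\}$ and $r_2(n)=|\Lambda_n|$. We shall see that a typical Laplace eigenvalue $n$ splits into a cluster of $r_2(n)/2$ levels of the given parity. Their density is the semicircle $\rho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$, on the scale
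$$
\Gamma_n=|\alpha|\sqrt{r_2(n)}\,A(\log n).
$$
We therefore define the local density of states by
$$
d(E)=\frac{r_2(n)}{2\Gamma_n}\,\rho\Big(\frac{E-n}{\Gamma_n}\Big)\quad\text{if } n-\tfrac12\leq E<n+\tfrac12,\quad n\geq 1,\quad r_2(n)>0,
$$
and by $d(E)=0$ otherwise.

Let $\Sine$ be the limiting point process in the bulk of the GOE, scaled to have density one. Let $\nu_r$ be the joint law, under its Palm measure, of the distances from a point to its first $r$ successors. Thus $\nu_1$ is the GOE spacing distribution of Gaudin and Mehta.

\subsection{Semiclassical measures}
We quantize symbols $a\in C^\infty(S^*\T^2)$ as in \cite{KU}. For $\xi\neq 0$ let $\theta_\xi$ be the argument of $\xi$, and put $\theta_0=0$. The symbol $e_{\zeta,k}(x,\phi)=e^{i\langle\zeta,x\rangle+ik\phi}$ corresponds to the unitary operator
$$
\Op(e_{\zeta,k})\,e^{i\langle\xi,x\rangle}=e^{ik\theta_\xi}e^{i\langle\xi+\zeta,x\rangle},
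$$
and $\Op(a)$ is defined by expanding $a$ in a Fourier series.

\subsection{Main result}

\begin{thm}\label{main}
For every $\alpha\neq0$, every $V_0$ as above and either parity, the following hold.
\begin{itemize}
\item[(A)] For every $r\geq1$ and every bounded continuous $F:\R^r\to\R$,
$$
\lim_{J\to\infty}\frac1J\sum_{j\leq J}F\big(d(E_j)(E_{j+1}-E_j),\dots,d(E_j)(E_{j+r}-E_j)\big)=\int F\,d\nu_r .
$$
\item[(B)] There is a set $\mathcal J$ of indices, of density one, such that for all $a\in C^\infty(S^*\T^2)$
$$
\lim_{\substack{j\to\infty\\ j\in\mathcal J}}\langle\Op(a)\psi_j,\psi_j\rangle=\int_{\T^2}\int_0^{2\pi}a(x,\phi)\,\frac{d\phi}{2\pi}\,dx .
$$
\item[(C)] Let $y_1,\dots,y_r\in\R^2$, and let $x$ be uniformly distributed in $\T^2$. As $j\to\infty$ in $\mathcal J$, the vector $\big(\psi_j(x+y_i/\sqrt{E_j})\big)_{i\leq r}$ converges in distribution to the centred Gaussian vector with covariances $J_0(|y_i-y_{i'}|)$, where $J_0$ is the Bessel function.
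\end{itemize}
\end{thm}

In particular the levels repel: the limiting proportion of normalized gaps below $s$ is asymptotic to $\pi^2s^2/12$ as $s\to0$. Since $\Sine$ has no multiple points, (A) with $r=2$ also gives a statement which involves no normalization at all.

\begin{cor}
We have $E_{j+1}>E_j$ for a set of $j$ of density one, and the ratios $(E_{j+2}-E_{j+1})/(E_{j+1}-E_j)$ have the same limiting distribution as in the bulk of the GOE.
\end{cor}

\begin{remark}
The potential \eqref{V} was designed for the purpose, and the random matrix behaviour occurs inside narrow clusters. The theorem does not prove the conjecture of \cite{BGS} for any chaotic flow.
\end{remark}

The proof starts, like Weinstein's analysis of clusters \cite{Weinstein}, by reducing $H$ near the energy $n$ to the matrix of $\cV$ on one eigenspace. For a typical level this matrix has size $N=(\log n)^{\log 2+o(1)}$. It has more entries than $n$ has digits, so the entries cannot become jointly equidistributed as $n$ varies. We show instead that, as the two largest prime factors of $n$ vary, every product of distinct signs occurring in the matrix has mean at most $\exp(-c(\log n)^{3/4})$. We then show that a bound $\exp(-N^{21/20})$ for these means is enough for universality. The two estimates fit together because $\frac{21}{20}\log2<\frac34$.

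Shifted Legendre symbols are a known source of almost independent signs \cite{AGHP}, and limited independence was used in \cite{SXT} to obtain the global semicircle law. For matrices with independent entries we rely on \cite{EKS}. The passage from additive relations in $\Lambda_n$ to Gaussian behaviour follows an idea of Bourgain \cite{Bourgain}; see also \cite{BB}.

\section{The matrix elements}

We let $X\to\infty$ and write
$$
L=\log X,\qquad \eps=A(L).
$$
The {\em weight} of a set of integers $n\leq X$ is the sum of $r_2(n)$ over the set; the total weight is asymptotic to $\pi X$. A property holds for {\em almost all} $n$ if the exceptions have weight $o(X)$. Unlike in \cite{KU}, eigenvalues are thus counted with multiplicity. Implied constants may depend on $\alpha$, $V_0$ and any fixed test functions, and $c,C$ denote positive constants. We shall use the classical bound
\begin{equation}\label{r2sq}
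\sum_{n\leq X}r_2(n)^2\ll XL .
\end{equation}

\subsection{The potential}

\begin{lem}\label{lem:V}
The series \eqref{V} defines a real, even function in $L^1(\T^2)$ which is smooth on $\T^2\setminus\{0\}$.
\end{lem}

\begin{proof}
For $t\in I_l$ we have $\log p_l\asymp t^{3/4}$, so $f^{(i)}(t)\ll_i\exp(Ci\,t^{3/4})$. The function $v(k)=(Af)(\log Q(k))$ vanishes near $k=0$ and is smooth, real and even on $\R^2$. Since $4/5>3/4$, each of its derivatives of order $i$ is $\ll_i|k|^{-i}A(\log Q(k))^{1/2}$.

Split $v$ smoothly into pieces supported where $|k|\asymp2^j$. By Poisson summation, the $i$-th derivatives of the corresponding piece of $V$ are
$$
\ll_{i,B}\exp(-cj^{4/5})\,2^{(2+i)j}(1+2^j|x|)^{-B}
$$
for every $B$, where $|x|$ is the distance to the origin in $\T^2$. Summing over $j$ proves the lemma.
\end{proof}

We record that
\begin{equation}\label{Vhat}
\widehat\cV(0)=0,\qquad \widehat\cV(k)\ll A(2\log|k|)\quad(k\neq0).
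\end{equation}

\subsection{Reduction to one circle}\label{sec:reduction}
Let $D_n=1+|-\Delta-n|$ and $T_n=D_n^{-1/2}\cV D_n^{-1/2}$. The following bound on Hilbert--Schmidt norms is proved in Section~\ref{sec:HS}.

\begin{prop}\label{prop:HS}
We have $\sum_{n\leq X}\|T_n\|_{\HS}^2\ll X\eps^{19/10}$.
\end{prop}

In particular $T_1$ is compact, so $\cV$ is form bounded with respect to $-\Delta$ with relative bound zero. Hence $H$ is self-adjoint with form domain $H^1(\T^2)$ and has compact resolvent. The min-max principle gives Weyl's law
\begin{equation}\label{weyl}
|\{j:E_j\leq X\}|\sim\pi X/2 .
\end{equation}

Put $N=r_2(n)/2$, and choose one point from each pair $\pm\xi\in\Lambda_n$. The functions $\sqrt2\cos\langle\xi,x\rangle$, respectively $\sqrt2\sin\langle\xi,x\rangle$, form an orthonormal basis of the Laplace eigenspace of our parity, which we identify with $\R^N$. In this basis $\cV$ has the matrix
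\begin{equation}\label{M}
(M_n)_{\xi\xi'}=\widehat\cV(\xi-\xi')\pm\widehat\cV(\xi+\xi'),
\end{equation}
with the plus sign for even and the minus sign for odd parity.

\begin{prop}\label{prop:cluster}
For almost all $n$, exactly $N$ of the $E_j$ lie in $(n-\frac12,n+\frac12)$. Moreover, there is a real symmetric matrix $\widetilde M_n$ with these $N$ numbers $E_j-n$ as its eigenvalues, and with orthonormal eigenvectors $u_j$, such that
$$
\|\widetilde M_n-M_n\|\ll\eps^{7/4},\qquad\|\psi_j-u_j\|_2\ll\eps^{9/10}.
$$
\end{prop}

\begin{proof}
Let $\gamma=\eps^{9/10}$. By Proposition~\ref{prop:HS}, we have $\|T_n\|\leq\gamma$ for all but $O(X\eps^{1/10})$ integers $n\leq X$. The exceptions have weight $o(X)$ by Cauchy--Schwarz and \eqref{r2sq}. By \eqref{r2sq} we may also assume that $N\leq L^2$.

We have $|-\Delta-n\mp\frac12|\geq D_n/4$ and $\gamma<1/4$. Hence $n\pm\frac12$ is not an eigenvalue of $-\Delta+s\cV$ for any $s\in[0,1]$. The eigenvalues are continuous in $s$, so the first assertion follows.

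Let $P$ be the projection onto the Laplace eigenspace, and put $P'=1-P$. Let $\psi_j$ have eigenvalue $n+z_j$ with $|z_j|<\frac12$. On the range of $P'$ we have $|-\Delta-n-z_j|\geq D_n/4$. Applying $P'$ to the eigenvalue equation gives
$$
\|D_n^{1/2}P'\psi_j\|\leq4\gamma\|D_n^{1/2}\psi_j\|\leq4\gamma\big(1+\|D_n^{1/2}P'\psi_j\|\big),
$$
so that $\|D_n^{1/2}P'\psi_j\|\ll\gamma$. Applying $P$ then gives
$$
\|(M_n-z_j)P\psi_j\|=\|P\cV P'\psi_j\|\ll\gamma^2 .
$$

Let $\Psi$ be the $N\times N$ matrix with columns $P\psi_j$. The entries of $\Psi^t\Psi-I$ are $O(\gamma^2)$. By polar decomposition there is an orthogonal matrix $U$ with $\|\Psi-U\|\ll N\gamma^2$. It follows that $\|M_nU-U\operatorname{diag}(z_j)\|\ll N\gamma^2$. We take $\widetilde M_n=U\operatorname{diag}(z_j)U^t$, and let the $u_j$ be the columns of $U$.
\end{proof}

\section{Signs on lattice circles}

We call a nonzero vector $\xi-\xi'$, with $\xi,\xi'\in\Lambda_n$, a {\em chord}, and we identify the chords $k$ and $-k$. A chord determines its endpoints up to order and a common change of sign. Hence each chord occurs in exactly one entry of \eqref{M} on or above the diagonal. This suggests the following definition.

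\begin{defn}\label{def:adm}
Attach two labels $k,k'$ to each unordered pair $a\neq b$ in $\{1,\dots,N\}$, and one label $k$ to each $a$, all labels being distinct. Fix weights with $|\beta_k-1|\leq N^{-1/5}$. For a vector of signs $\sigma=(\sigma_k)$, let $W(\sigma)$ be the symmetric matrix with
$$
W_{ab}=\frac{\beta_k\sigma_k+\beta_{k'}\sigma_{k'}}{\sqrt{2N}},\qquad W_{aa}=\frac{\beta_k\sigma_k}{\sqrt{2N}} .
$$
If $\sigma$ is random, we call $W(\sigma)$ {\em admissible} provided that
\begin{equation}\label{bias}
\Big|\E\prod_{k\in\cK}\sigma_k\Big|\leq\exp(-N^{21/20})
\end{equation}
for every nonempty set $\cK$ of labels.
\end{defn}

We fix the parameters
$$
h=\exp(-L^{1/10}),\quad\delta=\exp(-L^{4/5}),\quad Y=\exp(L^{1/100}),\quad Z=\exp(L^{9/10}).
$$
The aim of this section is the following result.

\begin{prop}\label{prop:families}
There are disjoint sets of integers $n\leq X$, called good families, which together contain almost all $n$ and have the following properties.
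\begin{enumerate}
\item On each good family $N=r_2(n)/2$ is constant, and $L^{2/3}\leq N\leq L^{7/10}$.
\item On each good family the points of $\Lambda_n$ can be labelled so that the argument of each point varies by $O(\delta)$.
\item A uniformly chosen member $n$ of a good family can be coupled with an admissible matrix $W$ so that $\|M_n/\Gamma_n-W\|\leq h^{1/2}$ with probability $1-o(1)$, uniformly in the family.
\end{enumerate}
\end{prop}

\subsection{Preliminary results}
The next two propositions are proved in Section~\ref{sec:nt}.

\begin{prop}\label{prop:anatomy}
Almost all $n$ have the following properties.
\begin{enumerate}
\item $X/L<n\leq Xe^{-2h}$ and $L^{2/3}\leq r_2(n)/2\leq L^{7/10}$.
\item $n=n_0q_1\cdots q_s$, where $n_0$ has no prime factor above $Y$, and $Y<q_1<\dots<q_s$ are primes congruent to $1$ modulo $4$. Moreover
$$
n_0\leq\exp(L^{1/50}),\qquad r_2(n_0)\leq L^{1/100},\qquad 2\leq s\leq2\log L .
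$$
\item $q_{s-1}>2Z$, and no two prime factors of $n$ above $Z$ have a ratio in $(1,e^h]$.
\end{enumerate}
\end{prop}

Identify $\Z^2$ with $\Z[i]$, and let $\pi_j$ be the Gaussian prime of norm $q_j$ with argument in $(0,\pi/4)$. Write $z^{+}=z$ and $z^{-}=\bar z$. Each $\xi\in\Lambda_n$ is uniquely of the form
\begin{equation}\label{type}
\xi=\mu\,\pi_1^{\epsilon_1}\cdots\pi_s^{\epsilon_s},\qquad\mu\in\Lambda_{n_0},\quad\epsilon\in\{+,-\}^s .
\end{equation}
We call $\epsilon$ the {\em type} of $\xi$.

\begin{prop}\label{prop:sep}
Almost all $n$ also have the following properties.
\begin{enumerate}
\item If $k,k'\in\Lambda_n-\Lambda_n$ and $k'\neq\pm k$, then $|Q(k)-Q(k')|\geq n\exp(-L^{1/40})$. This includes the case $k'=0$.
\item If $e\leq\log L$ and $\xi_1,\dots,\xi_e\in\Lambda_n$ have sum zero, with no vanishing proper subsum, then they all have the same type.
\end{enumerate}
\end{prop}

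We call $n$ {\em typical} if it has the properties in both propositions. We also need Weil's bound for character sums \cite[Chapter~II]{Schmidt}. Combined with the usual completion of sums, it takes the following form.

\begin{thm}[Weil]\label{thm:weil}
Let $p$ be an odd prime and let $c_1,\dots,c_K$, $K\geq1$, be distinct modulo $p$. For every real $\tau$ and every interval $I$ of length at most $p$,
$$
\sum_{m\in I}\Big(\frac{(m+c_1)\cdots(m+c_K)}{p}\Big)e^{i\tau m}\ll K\sqrt p\,\log p,
$$
with an absolute constant.
\end{thm}

\subsection{Construction of the families}
Cut $(0,\pi/4)$ into arcs of length $\asymp\delta$. A {\em box} $\mathfrak B$ is the set of $z\in\C$ with argument in one of these arcs and with $y\leq|z|^2<ye^h$, where $y=y(\mathfrak B)$ is an integral power of $e^h$. Let $\cP(\mathfrak B)$ be the set of Gaussian primes in $\mathfrak B$. Suppose that $y>Z$, so that $\delta\sqrt y\geq1$. Counting all Gaussian integers gives
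\begin{equation}\label{boxcount}
|\cP(\mathfrak B)|\ll\delta hy,\qquad
|\{\pi\in\cP(\mathfrak B):u-\delta\leq\log|\pi|^2\leq u\}|\ll\delta^2y\quad(u\in\R).
\end{equation}

Consider triples $(m,\mathfrak B',\mathfrak B'')$ such that, with $y'=y(\mathfrak B')$ and $y''=y(\mathfrak B'')$,
$$
Z<y'<y'',\qquad my'y''e^{2h}\leq X,
$$
and such that all prime factors of $m$ are less than $y'$. The {\em family} of such a triple consists of the integers
$$
n=m|\pi'|^2|\pi''|^2,\qquad\pi'\in\cP(\mathfrak B'),\quad\pi''\in\cP(\mathfrak B'').
$$
Here $|\pi'|^2$ and $|\pi''|^2$ are the two largest prime factors of $n$. The families are therefore disjoint, and $r_2(n)=4r_2(m)$ is constant on each. By Proposition~\ref{prop:anatomy}, every typical $n$ belongs to a family.

A family is {\em good} if it contains a typical integer $n_*$ and both of its boxes satisfy
\begin{equation}\label{rich}
|\cP(\mathfrak B)|\geq L^{-10}\delta h\,y(\mathfrak B).
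\end{equation}
By \eqref{boxcount}, the families which violate \eqref{rich} have total weight
$$
\ll L^{-10}\sum_{m}r_2(m)\sum_{\mathfrak B'}\delta hy'\sum_{\mathfrak B''}\delta hy''
\ll L^{-10}\sum_{m\leq X}\frac{r_2(m)}{m}\sum_{\mathfrak B'}\delta hX\ll XL^{-8}.
$$
So almost all $n$ lie in good families, and (1) of Proposition~\ref{prop:families} holds. Each point of $\Lambda_n$ is uniquely of the form $\mu\pi'^{\pm}\pi''^{\pm}$ with $\mu\in\Lambda_m$. We label it by $\mu$ and the two signs, and (2) follows.

\subsection{Proof of Proposition \ref{prop:families}}
It remains to prove (3). Fix a good family. The labelling of points induces a labelling of chords. For each chord $k$, let $s_k$ be the value of $\log(Q(k)/n)$ at $n=n_*$. By Proposition~\ref{prop:sep}(1),
\begin{equation}\label{sk}
|s_k|\ll L^{1/40},\qquad|s_k-s_{k'}|\gg\exp(-L^{1/40})\quad\text{for distinct chords }k,k'.
\end{equation}
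The vector $k/\sqrt n$ varies by $O(\delta)$ over the family. Hence, for every member $n$,
\begin{equation}\label{logQ}
\log Q(k)=\log n+s_k+O(\delta^{3/4}).
\end{equation}

{\em The signs.} If $n$ is uniform in the family, then $\pi'$ and $\pi''$ are independent and uniform in their sets. Add to each of $\log|\pi'|^2$ and $\log|\pi''|^2$ an independent random variable which is uniform in $[0,\delta]$, and call the results $u'$ and $u''$. By \eqref{boxcount} and \eqref{rich}, these have densities $\varphi',\varphi''\ll L^{10}/h$. Put
$$
u=\log m+u'+u'',\qquad\sigma_k=\chi(u+s_k)\in\{\pm1\}.
$$
Then $u=\log n+O(\delta)$. The variable $u$ has density $\ll L^{10}/h$, and it is supported in an interval $I$ of length at most one. All the points $u+s_k$ with $u\in I$ lie in $[L/2,2L]$. This interval meets at most two of the $I_l$, and $\log p_l\asymp L^{3/4}$ whenever $16^l\asymp L$.

The set of points of $[L/2,2L]$ which, for some $l$, lie within $2p_l^{-2}$ of an endpoint of a step of $I_l$ has measure $\ll\exp(-cL^{3/4})$. So with probability $1-o(1)$ none of the $N^2$ points $u+s_k$ lies in this set. In that case \eqref{logQ} gives
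$$
f(\log Q(k))=\sigma_k\quad\text{for all chords }k .
$$
Next put $\beta_k=A(\log n_*+s_k)/A(\log n_*)$. By \eqref{sk} we have $\beta_k=1+O(L^{1/40-1/5})$, so $|\beta_k-1|\leq N^{-1/5}$ for large $X$. Also
$$
A(\log Q(k))/A(\log n)=\beta_k+O(h).
$$
Every chord has length at least $X^{1/3}$, so the contribution of $V_0$ to \eqref{M} is $O(X^{-1})$. Now multiply each $\sigma_k$ by a fixed sign, to account for the parity and the sign of $\alpha$. We obtain
$$
\|M_n/\Gamma_n-W(\sigma)\|\ll Nh
$$
with probability $1-o(1)$.

{\em The correlations.} We must verify \eqref{bias}, which is not affected by fixed changes of sign. Let $\cK$ be a nonempty set of $K\leq N^2$ chords. Put $\Phi(u)=\prod_{k\in\cK}\chi(u+s_k)$ for $u\in I$, and $\Phi=0$ elsewhere. The density of $u$ is a translate of $\varphi'*\varphi''$. By Plancherel's theorem and Cauchy--Schwarz,
\begin{equation}\label{planch}
|\E\,\Phi(u)|\ll\|\varphi'\|_2\|\varphi''\|_2\sup_\tau|\widehat\Phi(\tau)|\ll\frac{L^{10}}{h}\sup_\tau\Big|\int_I\Phi(u)e^{-i\tau u}\,du\Big| .
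\end{equation}

Cut $I$ into at most $K+1$ intervals, on each of which every $u+s_k$ stays in a fixed $I_l$. On one such interval let $l$ be the largest index which occurs. Put $p=p_l$, and let $w\asymp L/p$ be the length of the steps of $I_l$. Cut the interval further at the points where some $u+s_k$ crosses an endpoint of a step of $I_{l-1}$. This gives $\ll Kp_{l-1}\ll Kp^{1/8}$ pieces. On each piece
$$
\Phi(u)=\pm\prod_{k\in\cK'}\chi_l(u+s_k),
$$
where $\cK'$ is the nonempty set of those $k\in\cK$ with $u+s_k\in I_l$.

Write $u=w(b+y)$ with $b\in\Z$ and $0\leq y<1$. For fixed $y$, the integer $b$ runs over an interval of length less than $p$, and
$$
\chi_l(u+s_k)=\Big(\frac{b+c_k}{p}\Big),\qquad c_k=\Big\lfloor y+\frac{s_k-16^l}{w}\Big\rfloor+1 .
$$
By \eqref{sk} the points $u+s_k$, $k\in\cK'$, lie in different steps of $I_l$. So the $c_k$ are distinct modulo $p$. By Theorem~\ref{thm:weil}, each piece contributes $\ll wK\sqrt p\log p$ to the integral in \eqref{planch}. Summing over all pieces, we get
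$$
|\E\,\Phi(u)|\ll\frac{L^{10}}{h}\,K^3L\,\max_p\,p^{-3/8}\log p\ll\exp(-cL^{3/4}),
$$
the maximum being over the at most two primes involved. Since $N^{21/20}\leq L^{0.735}$, this proves \eqref{bias}.\qed

\section{Comparison with independent signs}

Let $\omega$ be a vector of independent uniform signs. In this section $N\to\infty$, and all estimates are uniform over admissible matrices. We write $G(z)=(W-z)^{-1}$ and $\eta=N^{-9/10}$.

\subsection{Independent entries}
We use the following special case of the local law and of bulk universality.

\begin{thm}[Erd\H{o}s--Kr\"uger--Schr\"oder {\cite[Theorem~2.2, Corollary~2.6]{EKS}}]\label{thm:EKS}
Let $W$ be a real symmetric $N\times N$ matrix whose entries on and above the diagonal are independent and centred, with $|W_{ab}|\leq C/\sqrt N$ and $s_{ab}:=\E W_{ab}^2\geq c/N$. For $\im z>0$ let $m_a(z)$ be the solution of
$$
-1/m_a=z+\sum_bs_{ab}m_b,\qquad\im m_a>0,
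$$
and put $\rho_N(x)=(\pi N)^{-1}\sum_a\im m_a(x+i0)$. Fix $\kappa>0$. The following hold uniformly for $x$ with $\rho_N(x)\geq\kappa$.
\begin{enumerate}
\item For every $B$, every $a$, and $z=x+iy$ with $\eta\leq y\leq1$,
$$
\Prob\big(|G_{aa}(z)-m_a(z)|>N^{-1/40}\big)\ll_BN^{-B}.
$$
\item Let $x_i$ be the eigenvalues of $W$. The correlation functions of the point process $\{N\rho_N(x)(x_i-x)\}$, integrated against any fixed smooth function of compact support, converge to those of $\Sine$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:sc}
Let $m_{\rm sc}$ be the Stieltjes transform of $\rho$. For $W=W(\omega)$ we have $m_a(z)=m_{\rm sc}(z)+o(1)$, uniformly in $a$, in $0<\im z\leq1$, and for $\operatorname{Re}z$ in compact subsets of $(-2,2)$. In particular $\rho_N=\rho+o(1)$ on such subsets.
\end{lem}

\begin{proof}
We have $Ns_{ab}=1+o(1)$ for $a\neq b$, and $Ns_{aa}=\frac12+o(1)$. Let $m$ be the average of the $m_a$. The imaginary part of the equation gives $\im m_a\geq\frac13|m_a|^2\im m$. Hence the average of $|m_a|^2$ is at most $3$, and it follows that $-1/m_a=z+m+o(1)$ for all $a$.

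Some $m_a$ has modulus at most $\sqrt3$, so $|z+m|\gg1$. Therefore $m_a=-1/(z+m)+o(1)$ for all $a$, and $m^2+zm+1=o(1)$. In our range of $z$ the two roots of this quadratic have imaginary parts of opposite signs, bounded away from zero. Since $\im m>0$, the lemma follows.
\end{proof}

\subsection{Propagators}
Individual levels are resolved at times slightly larger than $N$. The next lemma shows that \eqref{bias} suffices to reach such times.

\begin{lem}\label{lem:transfer}
Let $W(\sigma)$ be admissible and fix $r$. For any indices $a_i,b_i$ and any $|t_i|\leq N^{101/100}$,
$$
\E\prod_{i\leq r}\big(e^{it_iW(\sigma)}\big)_{a_ib_i}=\E\prod_{i\leq r}\big(e^{it_iW(\omega)}\big)_{a_ib_i}+O(e^{-N}).
$$
\end{lem}

\begin{proof}
Put $\tau=\sum|t_i|$ and $K=2\lceil N^{103/100}\rceil$. The $K$-th derivative of the function $s\mapsto\prod_i(e^{ist_iW})_{a_ib_i}$ is at most $(\tau\|W\|)^K$ in absolute value. Since $K$ is even, Taylor's theorem gives
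$$
\Big|\prod_i\big(e^{it_iW}\big)_{a_ib_i}-\Pi\Big|\leq\frac{\tau^K}{K!}\tr W^K,
$$
where $\Pi$ is the Taylor polynomial of degree $K-1$, evaluated at $s=1$.

Both $\Pi$ and $\tr W^K$ are polynomials in the signs, and for each of them the absolute values of the coefficients have sum at most $N^{2K}$. By \eqref{bias}, their expectations under $\sigma$ and under $\omega$ differ by at most $N^{2K}\exp(-N^{21/20})\ll e^{-N}$.

The standard bound for the norm of a matrix with independent bounded entries \cite[Corollary~4.4.8]{Vershynin} is
$$
\Prob\big(\|W(\omega)\|>C(1+y/\sqrt N)\big)\leq4e^{-y^2}\qquad(y>0).
$$
It gives $\E\tr W(\omega)^K\leq N(C\sqrt{K/N})^K$. So, for both $\sigma$ and $\omega$, the expectation of the remainder is
$$
\ll N\Big(\frac{C\tau}{\sqrt{KN}}\Big)^K\leq N\big(C'N^{-1/200}\big)^K\ll e^{-N}.\qedhere
$$
\end{proof}

Suppose that $g_i(y)=\int\hat g_i(t)e^{ity}dt$, where $\int|\hat g_i|\ll N^C$, and where the integral of $|\hat g_i|$ over $|t|>N^{101/100}$ is $O_B(N^{-B})$ for every $B$. Then the lemma implies that, for every $B$,
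\begin{equation}\label{transfer}
\E\prod_{i\leq r}g_i(W(\sigma))_{a_ib_i}=\E\prod_{i\leq r}g_i(W(\omega))_{a_ib_i}+O_B(N^{-B}).
\end{equation}
This applies to $y\mapsto g(N\rho(x)(y-x))$, with $g\in C_c^\infty(\R)$ and $x$ in a compact subset of $(-2,2)$. It also applies to $y\mapsto\im(y-x-i\eta)^{-1}$.

\subsection{Eigenvalues and eigenvectors}
Let $W$ be a real symmetric matrix with eigenvalues $x_1\leq\dots\leq x_N$. For $\varphi\in C_c((-2,2))$ and $F\in C_c(\R^r)$ put
$$
S(W)=\frac1N\sum_{i\leq N-r}\varphi(x_i)F\big(N\rho(x_i)(x_{i+1}-x_i),\dots,N\rho(x_i)(x_{i+r}-x_i)\big).
$$
We allow $r=0$, in which case $F=1$ and $\int F\,d\nu_0=1$.

For $T\geq1$ and a real diagonal matrix $B=\operatorname{diag}(B_a)$ put
\begin{align*}
R(W)&=\frac1N\Big\|\frac1T\int_0^Te^{itW}Be^{-itW}dt\Big\|_{\HS}^2\\
&=\frac1T\int_{-T}^T\Big(1-\frac{|t|}T\Big)\frac1N\sum_{a,b}B_aB_b\big|(e^{itW})_{ab}\big|^2dt .
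\end{align*}
For every orthonormal eigenbasis $(u_i)$ of $W$ we have
\begin{equation}\label{variance}
\frac1N\sum_i\langle Bu_i,u_i\rangle^2\leq R(W).
\end{equation}

\begin{prop}\label{prop:rmt}
Let $W$ be admissible, and fix $\varphi$, $F$, $T$ and $\kappa>0$.
\begin{enumerate}
\item $\E\,S(W)=\int\varphi\rho\,dx\int F\,d\nu_r+o(1)$.
\item If $\tr B=0$ and $\|B\|\leq2$, then $\E\,R(W)\leq C/T+o(1)$, with $C$ absolute.
\item With probability $1-o(1)$, we have $\im G_{aa}(x+i\eta)\leq N^{1/20}$ for all $a$ and all $x\in\eta\Z$ with $|x|\leq2-\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $x=x_N$ vary in a compact subset of $(-2,2)$, and put $\Xi_x=\{N\rho(x)(x_i-x)\}$. By Theorem~\ref{thm:EKS}(2), Lemma~\ref{lem:sc} and \eqref{transfer}, all mixed moments of smooth, compactly supported linear statistics of $\Xi_x$ converge to those of $\Sine$. That process is determined by its moments. So $\Xi_x$ converges to it in distribution, and the number of points in a bounded interval is uniformly integrable.

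Fix a nonnegative $g\in C_c(\R)$ of integral one. For a configuration $\Xi$ with increasing points $y_i$ put
$$
\Psi(\Xi)=\sum_ig(y_i)F(y_{i+1}-y_i,\dots,y_{i+r}-y_i),
$$
omitting the terms with fewer than $r$ successors. The functional $\Psi$ is continuous at almost every configuration of $\Sine$, and it is bounded by a multiple of the number of points in the support of $g$. Hence $\E\,\Psi(\Xi_x)\to\int F\,d\nu_r$, uniformly for $x$ in compact sets.

For $x_i$ in a compact subset of $(-2,2)$, we have
$$
\int_{\operatorname{supp}\varphi}\varphi(x)\rho(x)\,g(N\rho(x)(x_i-x))\,dx=\frac{\varphi(x_i)+o(1)}{N},
$$
and only $x=x_i+O(1/N)$ contribute. By uniform continuity of $F$ it follows that
$$
S(W)=\int\varphi(x)\rho(x)\Psi(\Xi_x)\,dx+o(1),
$$
with a deterministic error term. Taking expectations gives (1).

(2) By Lemma~\ref{lem:transfer} we may take $W=W(\omega)$. Replacing all $\beta_k$ by $1$ changes $W$, and hence $e^{itW}$ for $|t|\leq T$, by $o(\sqrt N)$ in Hilbert--Schmidt norm. It therefore changes $R(W)$ by $o(1)$.

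After this replacement the law of $W$ is invariant under permutations of the indices. So $\E|(e^{itW})_{ab}|^2$ takes the same value for all $a\neq b$. Since $\sum_{a\neq b}B_aB_b=-\sum_aB_a^2\leq0$, the terms with $a\neq b$ may be discarded in an upper bound.

By Theorem~\ref{thm:EKS}(1) and Lemma~\ref{lem:sc}, $G_{aa}(x+i)\to m_{\rm sc}(x+i)$ in probability for $|x|<1$. Thus the spectral measure of the $a$-th basis vector converges to $\rho\,dx$ in probability, and $(e^{itW})_{aa}\to\int e^{itx}\rho(x)\,dx$. This last function of $t$ is square integrable, which proves (2).

(3) Theorem~\ref{thm:EKS}(1), Lemma~\ref{lem:sc} and the trivial bound $|G_{aa}|\leq1/\eta$ give $\E(\im G_{aa}(x+i\eta))^{60}\ll1$ for $W(\omega)$. By \eqref{transfer} the same holds for $W(\sigma)$. Now apply Markov's inequality to each of the $O(N^{19/10})$ pairs $(a,x)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

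Choose $n$ at random from the union of the good families, with probability proportional to $r_2(n)$. Conditionally on its family, $n$ is uniform. Put $W_n=\widetilde M_n/\Gamma_n$ when Proposition~\ref{prop:cluster} applies, and $W_n=0$ otherwise. Note that $\Gamma_n\gg\eps$. By Propositions~\ref{prop:cluster} and~\ref{prop:families}, in each family there is an admissible matrix $W$ such that
\begin{equation}\label{couple}
\|W_n-W\|\leq N^{-10}\quad\text{with overall probability }1-o(1).
\end{equation}
A perturbation of this size changes $S$, $R$ and $G_{aa}(x+i\eta)$ by $o(1)$, and both $S$ and $R$ are bounded. So Proposition~\ref{prop:rmt} holds for $W_n$, with $2N^{1/20}$ in place of $N^{1/20}$ in (3).

Given $J$, take $X=2J/\pi$. The clusters to which Proposition~\ref{prop:cluster} applies, with $n$ in a good family, contain $J+o(J)$ levels, and all of these lie below $X+1$. By \eqref{weyl}, they agree with the first $J$ levels up to $o(J)$ exceptions. Thus choosing $n$ as above, and then one level of its cluster uniformly, is the same as choosing $j\leq J$ uniformly, up to an event of probability $o(1)$.

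\subsection{Level spacings}
The eigenvalues of $W_n$ are $x_j=(E_j-n)/\Gamma_n$. Within a cluster,
$$
d(E_j)(E_{j+i}-E_j)=N\rho(x_j)(x_{j+i}-x_j).
$$
Proposition~\ref{prop:rmt}(1) with $r=0$ shows that the $x_j$ are asymptotically distributed according to $\rho$. In particular, the proportion of $j$ with $|x_j|>2-\kappa$ is $O(\kappa)+o(1)$.

Now apply Proposition~\ref{prop:rmt}(1) for general $r$, and let $\varphi$ increase to $1$ on $(-2,2)$. This proves (A) for $F$ of compact support. Since $\nu_r$ is a probability measure, (A) follows for all bounded continuous $F$.

\subsection{Equidistribution in phase space}
Regard the eigenvector $u_j$ as a real trigonometric polynomial with frequencies in $\Lambda_n$. Its coordinate of index $a=\pm\xi$ satisfies $u_j(a)^2=2|\hat u_j(\xi)|^2$. For $k\neq0$ put
$$
\mu_j(k)=\sum_{\xi\in\Lambda_n}|\hat u_j(\xi)|^2e^{ik\theta_\xi}.
$$
This vanishes for odd $k$, so let $k$ be even. By \cite[Proposition~3.7]{KU},
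$$
\sum_{n\leq X}\Big|\sum_{\xi\in\Lambda_n}e^{ik\theta_\xi}\Big|^2\ll_kX .
$$
Since $r_2(n)\geq L^{2/3}$ for almost all $n$, the average of $e^{ik\theta_\xi}$ over $\Lambda_n$ is $o(1)$ for almost all $n$.

In each family, let $B$ be the diagonal matrix with entries $\cos k\theta_\xi$, or with entries $\sin k\theta_\xi$, evaluated at $n_*$ and with the mean subtracted. By Proposition~\ref{prop:families}(2), the real and imaginary parts of $\mu_j(k)$ are equal to the two numbers $\langle Bu_j,u_j\rangle$ up to $o(1)$, for almost all $n$. Use \eqref{variance} and Proposition~\ref{prop:rmt}(2), and let $T\to\infty$ after $X\to\infty$. We find that $\mu_j(k)=o(1)$ for all but $o(J)$ indices $j\leq J$.

Next suppose that $|x_j|\leq2-2\kappa$, and let $x\in\eta\Z$ be nearest to $x_j$. On the event in Proposition~\ref{prop:rmt}(3),
$$
u_j(a)^2\leq2\eta\,\im G_{aa}(x+i\eta)\leq N^{-4/5}\quad\text{for all }a .
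$$
As $\kappa$ is arbitrary, this bound holds for all but $o(J)$ indices.

We apply these conclusions with $X$ running through the powers of two, and use the usual diagonal argument. This gives a set $\mathcal J$ of density one along which $n$ is typical (for a value of $X$ with $X\asymp j$), and
\begin{equation}\label{good}
\|\psi_j-u_j\|_2\to0,\qquad\max_\xi|\hat u_j(\xi)|\leq N^{-2/5},\qquad\mu_j(k)\to0\quad\text{for all }k\neq0 .
\end{equation}

We have $\langle\Op(e_{0,k})u_j,u_j\rangle=\mu_j(k)$. If $\zeta\neq0$ is fixed and $j\in\mathcal J$ is large, then $\zeta$ is not a chord, by Proposition~\ref{prop:sep}(1). Hence $\langle\Op(e_{\zeta,k})u_j,u_j\rangle=0$. The operators $\Op(e_{\zeta,k})$ are unitary and the Fourier series of $a$ converges absolutely, so (B) follows.

\subsection{Random waves}
By \eqref{good} we may replace $\psi_j$ by $u_j$. It suffices to treat a fixed real linear combination
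$$
\mathcal U(x)=\sum_ic_i\,u_j\big(x+y_i/\sqrt{E_j}\big)=\sum_{\xi\in\Lambda_n}v(\xi)e^{i\langle\xi,x\rangle}.
$$
Here $v(-\xi)=\overline{v(\xi)}$ and $v(\xi)\ll N^{-2/5}$. By \eqref{good}, the measures $\sum_\xi|\hat u_j(\xi)|^2\delta_{\theta_\xi}$ converge to the uniform measure on the circle. Therefore
$$
\sum_\xi|v(\xi)|^2\to\Sigma:=\sum_{i,i'}c_ic_{i'}J_0(|y_i-y_{i'}|).
$$

Fix $d$. Then
$$
\int_{\T^2}\mathcal U^d\,dx=\sum_{\xi_1+\dots+\xi_d=0}v(\xi_1)\cdots v(\xi_d).
$$
Every tuple in this sum splits into blocks of sum zero with no vanishing proper subsum. Blocks of length two are antipodal pairs, and their total contribution in absolute value is $O(1)$. By Proposition~\ref{prop:sep}(2), a block of length $e\geq3$ consists of points of one type. Each type contains $r_2(n_0)\leq L^{1/100}\leq N^{1/60}$ points. So the total contribution of such blocks in absolute value is
$$
\ll N\cdot N^{(e-1)/60}\cdot N^{-2e/5}\leq N^{-1/6}.
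$$

Up to $o(1)$, then, only tuples which split into antipodal pairs contribute. Those which do so in more than one way contribute $O(\max|v|^2)=o(1)$. Hence the moment tends to $(d-1)!!\,\Sigma^{d/2}$ for even $d$, and to zero for odd $d$. These are the Gaussian moments, and (C) follows.\qed

\section{Number theoretic background}\label{sec:nt}

\subsection{Proof of Proposition \ref{prop:HS}}\label{sec:HS}
Writing $D_n(\xi)=1+\big||\xi|^2-n\big|$, we have
$$
\|T_n\|_{\HS}^2\leq2\sum_{\substack{\xi\neq\xi'\\|\xi'|\leq|\xi|}}\frac{|\widehat\cV(\xi-\xi')|^2}{D_n(\xi)D_n(\xi')} .
$$
Put $R=\max(|\xi|,2\sqrt X)$. Call the pair $\xi,\xi'$ {\em near} if $|\xi-\xi'|<R^{49/50}$, and {\em far} otherwise. For far pairs, \eqref{Vhat} gives $|\widehat\cV(\xi-\xi')|^2\ll A(2\log R)^{1.96}$. For near pairs we use $\widehat\cV\ll1$.

{\em The range $|\xi|\leq2\sqrt X$.} Here
$$
\sum_{n\leq X}\frac1{D_n(\xi)D_n(\xi')}\ll\frac{L}{1+\big||\xi|^2-|\xi'|^2\big|}.
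$$
By \eqref{r2sq}, the far pairs contribute
$$
\ll\eps^{1.96}L\sum_{m,m'\leq4X}\frac{r_2(m)r_2(m')}{1+|m-m'|}\ll\eps^{1.96}XL^3 .
$$

For near pairs put $k=\xi-\xi'$ and $k^*=\xi+\xi'$, so that $|\xi|^2-|\xi'|^2=\langle k,k^*\rangle$. Given $k$ and the value of $\langle k,k^*\rangle$, there are $\ll\sqrt X\gcd(k_1,k_2)/|k|$ choices of $k^*$. The sum of this bound over $0<|k|<R^{49/50}$ is $\ll X^{99/100}L$. So the near pairs contribute $\ll X^{99/100}L^3$.

{\em The range $|\xi|>2\sqrt X$.} Here
$$
\sum_{n\leq X}\frac1{D_n(\xi)D_n(\xi')}\ll\frac{XL}{|\xi|^2(X+|\xi'|^2)} .
$$
Summing over $\xi'$, we bound the contribution of this range by
$$
XL\sum_{|\xi|>2\sqrt X}\frac{|\xi|^{-1/25}+A(2\log|\xi|)^{1.96}\log|\xi|}{|\xi|^2}\ll\eps^{1.96}XL^4 .
$$
All three contributions are $\ll X\eps^{19/10}$.\qed

\subsection{Proof of Proposition \ref{prop:anatomy}}
The weight of a set is the number of $\xi\in\Z[i]$ with $n=|\xi|^2$ in the set. So we may work with a uniformly chosen nonzero Gaussian integer $\xi$ of norm at most $X$. It is divisible by a given $\gamma$ with probability $O(|\gamma|^{-2})$. The condition $X/L<n\leq Xe^{-2h}$ clearly holds with probability $1-o(1)$.

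We use the Tur\'an--Kubilius inequality in $\Z[i]$. Given a set of Gaussian primes of norm at most $X$, taken up to units, let $\Sigma$ be the sum of $|\pi|^{-2}$ over the set. The inequality says that the number of prime factors of $\xi$ in the set, counted with or without multiplicity, differs from $\Sigma$ by $O(\sqrt{1+\Sigma})$ in mean square. Recall also that $\sum_{|\pi|^2\leq y}|\pi|^{-2}=\log\log y+O(1)$. It follows that almost all $\xi$ have
\begin{itemize}
\item $(1+o(1))\log L$ prime factors in all,
\item $(\frac1{100}+o(1))\log L$ prime factors of norm at most $Y^2$,
\item $(\frac1{10}+o(1))\log L$ prime factors of norm above $2Z$.
\end{itemize}

The number of rational primes dividing $\xi$ has bounded mean. Moreover $r_2(n)=4\prod(e_q+1)$, where $e_q$ is the exponent in $n$ of the prime $q\equiv1\bmod4$. Hence, almost always,
$$
r_2(n)=L^{\log2+o(1)},\qquad r_2(n_0)\leq L^{(\log2)/100+o(1)} .
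$$
Since $2/3<\log2<7/10$, this gives the stated bounds for $r_2$.

The probability that $q^2\mid n$ for some prime $q>Y$ is $\ll\sum_{q>Y}q^{-2}=o(1)$. Outside this event the prime factors of $n$ above $Y$ are simple, and therefore congruent to $1$ modulo $4$. The bounds for $s$ and $q_{s-1}$ now follow from the list above. The mean of $\log n_0$ is $O(\log Y)$, so $n_0\leq\exp(L^{1/50})$ almost always.

Finally, the probability that $n$ has prime factors $q,q'$ with $Z<q<q'\leq qe^h$ is
$$
\ll\sum_{Z<q\leq X}\ \sum_{q<q'\leq qe^h}\frac1{qq'}\ll hL=o(1),
$$
where we have summed over all integers $q,q'$.\qed

\subsection{Proof of Proposition \ref{prop:sep}}
Let $n$ be as in Proposition~\ref{prop:anatomy}. In \eqref{type}, replace $\pi_1,\dots,\pi_s$ by complex variables $z_1,\dots,z_s$. Each $\xi\in\Lambda_n$ then becomes a function $\xi(z)$ which is $\R$-linear in each variable. Consider the polynomials
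\begin{equation}\label{P}
P(z)=Q\big(\xi_1(z)+\dots+\xi_e(z)\big)-Q\big(\xi'_1(z)+\dots+\xi'_{e'}(z)\big),
\end{equation}
where $0\leq e,e'\leq\log L$ and all $\xi_i,\xi_i'\in\Lambda_n$. There are at most $L^{2\log L}$ of them. Each is a real quadratic form in each variable $z_j\in\R^2$ separately.

\begin{lem}\label{lem:generic}
For almost all $n$, every polynomial \eqref{P} which does not vanish identically satisfies $|P(\pi_1,\dots,\pi_s)|\geq n\exp(-L^{1/40})$.
\end{lem}

\begin{proof}
For $0\leq j\leq s$, let $\mathcal M_j$ be the maximum of
$$
\big|P(\pi_1/|\pi_1|,\dots,\pi_j/|\pi_j|,z_{j+1},\dots,z_s)\big|
$$
over unit vectors $z_{j+1},\dots,z_s$.

We first bound $\mathcal M_0$ from below. The coefficients of $P$ lie in $\Z[\vartheta]$, and they and their conjugates are $\ll2^s(\log L)^2n_0$. A nonzero coefficient has algebraic norm at least one in absolute value, so its own absolute value is at least $\exp(-3L^{1/50})$. The coefficients of a binary quadratic form are bounded by twice its maximum on the unit circle. Applying this in each variable, we obtain
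$$
\mathcal M_0\geq2^{-s}\exp(-3L^{1/50}).
$$
If $\mathcal M_j\geq\mathcal M_{j-1}/Y$ for all $j\geq 1$, then for large $X$
$$
|P(\pi_1,\dots,\pi_s)|=\frac n{n_0}\mathcal M_s\geq\frac{n\,\mathcal M_0}{n_0Y^s}\geq n\exp(-L^{1/40}).
$$

It remains to bound the weight of those $n$ for which $\mathcal M_j<\mathcal M_{j-1}/Y$ for some $P$ and $j$. Write $n=mq_j$. The pair $(m,j)$ determines $n_0$, $s$, the primes $\pi_1,\dots,\pi_{j-1}$, and the list of polynomials \eqref{P}. For each $P$ in the list, fix a point at which $\mathcal M_{j-1}$ is attained, and freeze $z_{j+1},\dots,z_s$ at their values there. We obtain a binary quadratic form in $z_j$ which depends only on $m$, $j$ and $P$. Its maximum modulus on the unit circle is $\mathcal M_{j-1}$, while at $\pi_j/|\pi_j|$ its modulus is less than $\mathcal M_{j-1}/Y$. This confines the argument of $\pi_j$ to at most four arcs of total length $O(Y^{-1/2})$.

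Since $Y<|\pi_j|^2\leq X/m$, the number of Gaussian integers $\pi_j$ which are available is
$$
\ll Y^{-1/2}X/m+\sqrt{X/m}\ll Y^{-1/2}X/m .
$$
As $r_2(n)=2r_2(m)$, the weight in question is
$$
\ll(\log L)\,L^{2\log L}\,Y^{-1/2}X\sum_{m\leq X}\frac{r_2(m)}m=o(X).\qedhere
$$
\end{proof}

We now deduce the proposition. The numbers $1,\vartheta,\vartheta^2$ are linearly independent over $\Q$. So for integer vectors, $Q(k)=Q(k')$ forces $k'=\pm k$. In the situation of (1), $Q(k)-Q(k')$ is therefore a nonzero value of a polynomial \eqref{P}, and Lemma~\ref{lem:generic} applies.

In the situation of (2), the polynomial $Q(\xi_1(z)+\dots+\xi_e(z))$ vanishes at $(\pi_1,\dots,\pi_s)$. By the lemma it vanishes identically. Since $Q$ is definite, $\xi_1(z)+\dots+\xi_e(z)=0$ for all $z$. The $2^s$ monomials $z_1^{\epsilon_1}\cdots z_s^{\epsilon_s}$ are linearly independent over $\C$, so the points of each type have sum zero. As no proper subsum vanishes, only one type occurs.\qed

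\end{document}
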